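\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Cev}{C^\infty_{\mathrm{ev}}}
\newcommand{\ds}{\mathrm{d}^{\mathrm s}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{The X-ray transform on anti-de Sitter and globally hyperbolic spacetimes: injectivity, support theorems and rigidity without analyticity}
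\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the X-ray transform over boundary-anchored spacelike geodesics is locally injective, up to gauge, on every smooth even asymptotically anti-de Sitter spacetime, including in dimension $2+1$. Consequently, a spacetime whose renormalized lengths are locally those of the vacuum is locally anti-de Sitter. We also prove injectivity up to gauge of the timelike X-ray transform of compactly supported tensors on every smooth globally hyperbolic spacetime with noncompact Cauchy surface and no timelike conjugate points. No analyticity, stationarity, smallness or genericity is assumed. Both results follow from a local theorem for smooth affine connections, which needs only one strictly convex direction and the geodesics close to it.
\end{abstract}

\section{Introduction}\label{sec:intro}

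Let $\overline M$ be a manifold with boundary, of dimension $n\ge2$, whose interior $M$ carries a smooth metric given in a collar of $\partial M$ by
\begin{equation}\label{eq:metric}
 g=\frac{dr^2+h_{r^2}}{r^2}.
\end{equation}
Here $h_\rho$, $\rho\geq 0$, is a smooth family of nondegenerate metrics on $\partial M$. We are interested in the X-ray transform of a symmetric $m$-tensor $f$,
\begin{equation}\label{eq:Xray}
 If(\gamma)=\int f(\gamma(t),\dot\gamma(t))\,dt,\qquad f(x,v):=f_x(v,\dots,v),
\end{equation}
where $\gamma$ is a unit-speed geodesic with both ends on $\partial M$. If $h_0$ is Riemannian then $g$ is asymptotically hyperbolic, the model being the Poincar\'e disk. If $h_0$ is Lorentzian then $g$ is asymptotically anti-de Sitter (AdS). The Poincar\'e disk is a time slice of AdS$_3$, so the Lorentzian case $n=3$ is the time-dependent version of the hyperbolic X-ray transform. It is also the case in which renormalized lengths of geodesics represent entanglement entropies \cite{HRT}. For $m=2$, the transform \eqref{eq:Xray} linearizes the problem of recovering the spacetime from these lengths \cite{PR}.

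On the Poincar\'e disk the transform is understood in detail. Its range is described by moment conditions \cite{BC}, and Eptaminitakis, Monard and Zou \cite{EMZ} obtained singular value decompositions and sharp mapping properties from the projective equivalence with the Euclidean disk. For asymptotically hyperbolic metrics there are global injectivity results \cite{GGSU}, and local ones \cite{EG} based on projective compactification and the method of Uhlmann and Vasy \cite{UV,SUV}. In Lorentzian signature, perturbations of exact AdS are studied in \cite{FGHMV}, and four-dimensional spacetimes are studied by means of extremal surfaces in \cite{BCFK}.

The method of \cite{UV} is elliptic. It needs every covector to be conormal to a direction that is tangent to the boundary and strictly convex. On the boundary of AdS$_3$ only the spacelike directions are convex, and an open set of covectors is missed. The same difficulty arises for the transform over timelike geodesics of any spacetime, which linearizes the Lorentzian boundary rigidity problem \cite{ADH,LOY}: no timelike covector is conormal to a timelike geodesic. In flat space, such limited-angle problems are solved by computing moments \cite{St}. For analytic geometries they are solved by analytic microlocal analysis \cite{BQ,KS,MST}. Neither tool is available for smooth time-dependent metrics, and for general smooth weights uniqueness can fail \cite{Bo}.

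In this article we prove uniqueness for smooth metrics. The results are as follows.

$\bullet$ Theorem \ref{thm:AdSlocal} gives local injectivity of \eqref{eq:Xray} up to gauge, for all $m$ and $n$, from short geodesics close to a single spacelike direction. Theorem \ref{thm:AdSglobal} extends it to the region swept out by a family of geodesics without conjugate points.

$\bullet$ Theorem \ref{thm:vacuum} is nonlinear. Symmetries of the renormalized length extend to Killing fields, and the lengths of the vacuum characterize AdS locally.

$\bullet$ Theorem \ref{thm:timelike} gives injectivity of the timelike X-ray transform on globally hyperbolic spacetimes, and Corollary \ref{cor:deformation} gives deformation rigidity.

$\bullet$ Theorems \ref{thm:local} and \ref{thm:support} are the underlying statements for affine connections.

Two recent Riemannian works are the closest in spirit. Local injectivity on smooth surfaces is proved in \cite{Surf}. Solenoidal injectivity on all simple manifolds has been announced by Paternain (see the account in \cite{Surf}), and \cite{Two} reduces it to two local results on the unit sphere bundle, in which analyticity in the velocity plays a central role. For Riemannian metrics, Theorems \ref{thm:local} and \ref{thm:support} should be expected to overlap with these works, and no priority is claimed in that case. The proofs below do not use them. We also draw on the complexified velocities of \cite{Le,BP}, on Carleman estimates in vertical Fourier modes \cite{PS}, and on subellipticity of pseudoconcave structures \cite{HN}.

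We do not solve the nonlinear problem for two arbitrary smooth metrics. Its pseudo-linearization has a weight that is only smooth in the velocity, and our argument does not apply to such weights.

The next section contains the precise statements, followed by an outline.

\section{Main results}\label{sec:main}

\subsection{Preliminaries}

All tensors are real. All connections are smooth, torsion-free and \emph{equiaffine}, meaning that they locally preserve a volume form. Levi-Civita connections of any signature are examples. We write $X$ for the geodesic vector field on $TM$ and $\Phi_t$ for its flow. If a symmetric $(m-1)$-tensor $q$ is viewed as a function on $TM$, then $Xq=\ds q$ is its symmetrized covariant derivative. When $m=0$, an $(m-1)$-tensor is zero by convention, so that ``$f=\ds q$'' means $f=0$.

For $g$ as in \eqref{eq:metric}, put $\rho=r^2$, extended positively to $M$. Let $\overline M_{\rm ev}$ be $\overline M$ with $\rho$ as boundary coordinate, and let $\Cev$ denote the smooth tensors on $\overline M_{\rm ev}$. By Section \ref{sec:proj}, the geodesics of $g$ are reparameterized geodesics of a connection $\widehat\nabla$ that extends smoothly across $\rho=0$. We call an oriented geodesic \emph{anchored} if its closure is a compact $\widehat\nabla$-geodesic segment transversal to $\partial M$ at both ends. Anchored geodesics are spacelike. We say that one has \emph{no conjugate points} if its closure has none for $\widehat\nabla$.

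Let $p\in\partial M$ and $v_0\in T_p\partial M$ with $h_0(v_0,v_0)>0$. Fix coordinates on $\partial M$ and a small $\delta>0$. Suppose that $y_-\ne y_+$ are boundary points within $\delta$ of $p$, and that $y_+-y_-$ makes an angle less than $\delta$ with $v_0$. Then a unique short anchored geodesic joins $y_-$ to $y_+$. We denote the set of these geodesics by $\G_\delta(p,v_0)$.

\subsection{Asymptotically anti-de Sitter spacetimes}

Fix $\nu>-1$. For $m=0$, the class of integrands below is the one used in \cite{EMZ}.

\begin{theorem}\label{thm:AdSlocal}
Let $f\in r^{2\nu+2-2m}\Cev$ be a symmetric $m$-tensor with $If=0$ on $\G_\delta(p,v_0)$ for some $\delta>0$. Then near $p$ we have $f=\ds q$ with $q\in r^{2\nu+4-2m}\Cev$.
\end{theorem}

\begin{theorem}\label{thm:AdSglobal}
Let $O\subset\partial M$ be open, and let $\G$ be a connected open set of anchored geodesics with ends in $O$ and no conjugate points. Assume that for each $p\in O$ it contains some $\G_\delta(p,v_0)$. If $f\in r^{2\nu+2-2m}\Cev$ and $If=0$ on $\G$, then $f$ is locally of the form $\ds q$ on the union of the geodesics in $\G$. In particular, if $m=0$ then $f$ vanishes there.
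\end{theorem}

The \emph{renormalized length} of the geodesic $\gamma\in\G_\delta(p,v_0)$ with ends $y_\pm$ is
\[
 L(y_-,y_+)=\lim_{\eps\to0}\big(\operatorname{length}(\gamma\cap\{r\ge\eps\})+2\log\eps\big).
\]

\begin{theorem}\label{thm:vacuum}
{\rm(a)} Let $Y$ be a vector field on $\partial M$ near $p$ with $\mathcal L_Yh_0=2\omega h_0$. Suppose that
\begin{equation}\label{eq:covariance}
 (Y_{y_-}+Y_{y_+})L=\omega(y_-)+\omega(y_+)\qquad\text{on }\G_\delta(p,v_0).
\end{equation}
Then $Y$ is the boundary value of a Killing field of $g$ defined near $p$.

{\rm(b)} Suppose that $h_0=e^{2\varsigma}\eta$ near $p$, where $\eta$ has constant coefficients, and that
\[
 L(y_-,y_+)=\log\eta(y_+-y_-,y_+-y_-)+\varsigma(y_-)+\varsigma(y_+)\qquad\text{on }\G_\delta(p,v_0).
\]
Then $g$ has constant curvature $-1$ near $p$.
\end{theorem}

\subsection{The timelike X-ray transform}

We now let $\gamma$ in \eqref{eq:Xray} range over the inextendible timelike geodesics of a spacetime. As usual, $J^\pm$ denote causal futures and pasts.

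\begin{theorem}\label{thm:timelike}
Let $(M,g)$ be a connected smooth globally hyperbolic spacetime with noncompact Cauchy surface and no conjugate points along timelike geodesics. Let $f$ be a smooth symmetric $m$-tensor supported in a compact set $K$. If $If=0$ on all timelike geodesics, then $f=\ds q$ with $q$ smooth and supported in the compact set $J^+(K)\cap J^-(K)$.
\end{theorem}

\begin{remark}
For compact Cauchy surfaces the same proof applies if one timelike geodesic misses $K$. Some such condition is necessary: on flat $\Rm\times\mathbb T^{n-1}$, every compactly supported function of time with mean zero is in the kernel.
\end{remark}

\begin{corollary}\label{cor:deformation}
Let $g_s$, $0\le s\le1$, be a smooth family of metrics as in Theorem \ref{thm:timelike}, all equal outside a compact set $K$. Assume that they have the same timelike lens data, in the following sense. If a future timelike $g_s$-geodesic $[0,1]\to M$ starts outside $J^+(K)$ and ends outside $J^-(K)$, then for every $s'$ the $g_{s'}$-geodesic $[0,1]\to M$ with the same initial velocity has the same endpoint. Then $g_s=\Psi_s^*g_0$ for a compactly supported isotopy $\Psi_s$.
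\end{corollary}

\subsection{Affine connections}

Here $M$ is any manifold without boundary, of dimension $n\ge2$, with a connection $\nabla$, and $f$ is a smooth symmetric $m$-tensor.

\begin{theorem}\label{thm:local}
Let $v_0\in T_pM$, and let $\rho$ be a smooth function near $p$ with
\[
 \rho(p)=0,\qquad d\rho(p)\ne0,\qquad d\rho(v_0)=0,\qquad \nabla^2\rho(v_0,v_0)<0 .
\]
Let $u$ be smooth and positively homogeneous of degree $m-1$ on a conic neighborhood of $(p,v_0)$ in $TM$. If $Xu=f$ and $u=0$ where $\rho<0$, then near $(p,v_0)$ the function $u$ is a smooth symmetric $(m-1)$-tensor.
\end{theorem}

Let $\U\subset TM\setminus0$ be an open set of vectors $\zeta$ whose geodesics $\gamma_\zeta$ are defined on $[0,1]$, with both endpoints outside $\supp f$. Call $(\zeta,t)\in\U\times[0,1]$ \emph{regular} if there is a smooth symmetric $(m-1)$-tensor $q$ near $\gamma_\zeta(t)$ such that
\[
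 \int_0^{t'}f(\Phi_s\zeta')\,ds=q(\Phi_{t'}\zeta')\qquad\text{for all $(\zeta',t')$ near $(\zeta,t)$.}
\]
In that case $f=\ds q$ near $\gamma_\zeta(t)$. Call $\zeta$ regular if $(\zeta,t)$ is regular for all $t\in[0,1]$.

\begin{theorem}\label{thm:support}
Assume that $\U$ is connected, and that for every $\zeta\in\U$ the segment $\gamma_\zeta$ has no conjugate points and $\int_0^1f(\Phi_s\zeta)\,ds=0$. If one $\zeta\in\U$ is regular, for instance if one segment misses $\supp f$, then all are regular.
\end{theorem}

\smallskip
\noindent\textbf{Outline.} Section \ref{sec:prelim} collects facts on projective equivalence and boundary determination. Theorem \ref{thm:local} is proved in two steps. Section \ref{sec:analytic} shows that $u$ is analytic in the velocity near $v_0$. Section \ref{sec:continuation} continues $u$ through complex velocities to the real directions on which there are no data, and deduces that it is a polynomial. The remaining results are proved in Section \ref{sec:proofs}.

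\section{Preliminaries}\label{sec:prelim}

\subsection{Projective equivalence}\label{sec:proj}

For a smooth function $\phi$, the connection $\widehat\nabla_YZ=\nabla_YZ+d\phi(Y)Z+d\phi(Z)Y$ is again torsion-free and equiaffine. Its geodesic vector field is $\widehat X=X-2d\phi(v)\,v\cdot\partial_v$. Hence it has the same geodesics, with affine parameter $d\tau=e^{2\phi}dt$. For $u$ homogeneous of degree $m-1$,
\begin{equation}\label{eq:proj}
 \widehat X\big(e^{2(m-1)\phi}u\big)=e^{2(m-1)\phi}Xu,\qquad
 \int f\Big(\gamma,\frac{d\gamma}{dt}\Big)dt=\int e^{2(m-1)\phi}f\Big(\gamma,\frac{d\gamma}{d\tau}\Big)d\tau .
\end{equation}
At a point where $d\phi=0$, the curvatures are related by
\begin{equation}\label{eq:projcurv}
 \widehat R(e,v)v=R(e,v)v-\nabla^2\phi(v,v)\,e+\nabla^2\phi(e,v)\,v .
\end{equation}

As in \cite{EG}, apply this to $g=d\rho^2/4\rho^2+h_\rho/\rho$ with $e^{2\phi}=\rho$. Let the index $0$ refer to $\rho$, and write $h'=\partial_\rho h$. Then
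\[
 \widehat\Gamma^0_{ij}=2h_{ij}-2\rho h'_{ij},\qquad \widehat\Gamma^k_{0j}=\tfrac12h^{kl}h'_{lj},\qquad \widehat\Gamma^k_{ij}=\Gamma^k_{ij}(h_\rho),
\]
and the other symbols vanish. Extending $h_\rho$ to $\rho<0$ extends $\widehat\nabla$ smoothly, and the extension preserves $\sqrt{|\det h|}\,d\rho\,dy$. For $v\in T\partial M$ we obtain
\begin{equation}\label{eq:convex}
 \widehat\nabla^2\rho(v,v)=-2h_0(v,v).
\end{equation}
Thus $\rho$ is strictly concave along $\widehat\nabla$-geodesics close to a spacelike $(p,v_0)$. In a convex normal neighborhood of $p$ this gives the geodesics of $\G_\delta(p,v_0)$, depending smoothly on $y_\pm$.

\subsection{Boundary determination}

\begin{lemma}\label{lem:jets}
Let $O\subset\partial M$ be open and let $\hat f\in\rho^\nu\Cev$, $\nu>-1$. Suppose that for each $p\in O$ the $\widehat\nabla$-integrals of $\hat f$ vanish on some $\G_\delta(p,v_0)$. Then there is $\hat q\in\rho^{\nu+1}\Cev$ on $M\cup O$ such that $\hat f-\widehat X\hat q$ vanishes to infinite order on $O$.
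\end{lemma}

\begin{proof}
Write $\hat f=\rho^\nu f_0$. For $v\in T_p\partial M$ near $v_0$, take the geodesic through $(\rho,y)=(\eps^2,p)$ with velocity $(0,v)$. By \eqref{eq:convex}, $\eps^{-2}\rho(\gamma(\eps\tau))\to1-h_0(v,v)\tau^2$ in $C^2_{\rm loc}$. The integral of $\hat f$ is therefore $c\,\eps^{2\nu+1}(f_0(p,v)+o(1))$ with $c>0$. So the polynomial $f_0(p,\cdot)$ vanishes on $T_p\partial M$, and $f_0=d\rho\cdot a+\rho f_1$ with $a,f_1$ smooth. The tensor $\hat f-\widehat X(\rho^{\nu+1}a)/(\nu+1)$ lies in $\rho^{\nu+1}\Cev$ and has the same integrals as $\hat f$. Iterate and apply Borel's lemma.
\end{proof}

\section{Analyticity in the velocity}\label{sec:analytic}

\begin{proposition}\label{prop:analytic}
Under the hypotheses of Theorem \ref{thm:local}, there is a coordinate neighborhood $O$ of $p$ such that $v\mapsto u(\cdot,v)\in L^2(O)$ extends holomorphically to a neighborhood of $v_0$ in $\Cm^n$.
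\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Make a projective change with $d\phi(p)=0$ and $\nabla^2\phi(v_0,v_0)$ large. By \eqref{eq:proj} this only multiplies $u$ and $f$ by a function of $x$. By \eqref{eq:projcurv} we may then assume that, for some one-form $\vartheta$, the endomorphism
\[
 \mathsf Re:=R(e,v)v-\vartheta(e)v
\]
satisfies $\mathsf Re\cdot e\le-2|e|^2$ at $(p,v_0)$, in the given coordinates.

Take a flow box $\Sigma\times(-2t_1,2t_1)\subset TM$, where $\Sigma$ is transversal to $X$ at $(p,v_0)$. For $(x,v)$ in the box, let $Q$ be the inner product on $T_xM$ obtained by parallel transport of the Euclidean one from $\Sigma$. Choose $t_1$ and then $\Sigma$ small. Then $Q(\mathsf Re,e)\le-Q(e,e)$ throughout the box. Since $\nabla^2\rho(v_0,v_0)<0$, we also have $u=0$ where the flow time satisfies $|t|\ge t_1$. Let $0\le\chi\le1$ be a smooth flow-invariant function, compactly supported in $\Sigma$ and equal to $1$ near $(p,v_0)$.

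\smallskip
\emph{Step 2: the differentiated equation.} Add a variable $e\in T_xM$ and put
\begin{align*}
 X&=v\cdot\partial_x-\Gamma(v,v)\cdot\partial_v-\Gamma(v,e)\cdot\partial_e,\qquad E=e\cdot\partial_v,\\
 H&=e\cdot\partial_x-\Gamma(e,v)\cdot\partial_v-\Gamma(e,e)\cdot\partial_e .
\end{align*}
These fields satisfy
\[
 [E,X]=H,\qquad[E,H]=0,\qquad[X,H]=R(e,v)v\cdot\partial_v+R(e,v)e\cdot\partial_e .
\]
If $\varrho\,dx$ is a parallel volume form, all three preserve $\varrho^3dx\,dv\,de$. Norms and inner products refer to this measure. The function $u_j=E^ju$ is a homogeneous polynomial of degree $j$ in $e$, and
\begin{equation}\label{eq:uj}
 \partial_eu_j=j\,\partial_vu_{j-1},\qquad Xu_j+jHu_{j-1}=0\quad(j>m).
\end{equation}
Put $\omega_j=\chi^j\exp(-Q(e,e)/4)$, so that $X\omega_j=0$, and
\[
 N_j=j\|\omega_ju_j\|+\|\omega_jXu_j\| .
\]
We will show that, for large $j$,
\begin{equation}\label{eq:induction}
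 N_j\le Cj^{3/2}N_{j-1}.
\end{equation}
Here and below, constants are independent of $j$.

Let $\|\cdot\|_Q$ be the norm of $L^2(\exp(-Q(e,e)/2)\,de)$. A homogeneous polynomial $P$ of degree $j\geq1$ satisfies
\begin{equation}\label{eq:gauss}
 \|Q(e,e)^{1/2}P\|_Q^2=(2j+n)\|P\|_Q^2,\quad \||e|^lP\|_Q\le C_lj^{l/2}\|P\|_Q,\quad\|\partial_eP\|_Q\le Cj^{1/2}\|P\|_Q .
\end{equation}
The first two follow from polar coordinates, and the third from the Hermite expansion.

\smallskip
\emph{Step 3: a Carleman identity.} Fix a large $j$ and write
\[
 W=\omega_ju_{j-1},\qquad a=E\log\omega_j,\qquad b=H\log\omega_j=-Xa,\qquad k=j-\tfrac12 .
\]
The function $W$ has compact support in $(x,v)$ and Gaussian decay in $e$. Its factor $\chi^j$ absorbs all negative powers of $\chi$ below, so we may integrate by parts freely. Equation \eqref{eq:uj} reads $X(E-a)W+j(H-b)W=0$. This is $(S+A)W=0$, where
\[
 S=\tfrac12(XE+EX)-kb,\qquad A=kH-aX+\tfrac12b
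\]
are symmetric and skew-symmetric respectively. Integration by parts gives
\[
 2\langle SW,AW\rangle=-\langle[X,A]W,EW\rangle-\langle[E,A]W,XW\rangle+k\langle(kHb-aXb)W,W\rangle .
\]
Computing the commutators, we find
\begin{equation}\label{eq:carleman}
\begin{split}
 0={}&\|SW\|^2+\|AW\|^2-k\langle[X,H]W,EW\rangle-\langle bXW+\tfrac12(Xb)W,EW\rangle\\
 &+\langle(Ea)XW+aHW-\tfrac12(Eb)W,XW\rangle+k\langle(kHb-aXb)W,W\rangle .
\end{split}
\end{equation}

\emph{Step 4: estimates.} Write $N=N_{j-1}$ and $D=\|\omega_ju_j\|$. Then $\|W/\chi\|\le2N/j$ and $\|XW/\chi\|\le N$. We have the pointwise bounds
\[
 |a|+|b|+|Xb|\le C\,\frac{j|e|+|e|^3}{\chi},\qquad |Ea|+|Eb|+|Hb|\le C\,\frac{j|e|^2+|e|^4}{\chi^2}.
\]
By \eqref{eq:gauss}, the two numerators count as $j^{3/2}$ and $j^2$. Hence
\begin{equation}\label{eq:EWHW}
 \|EW-\omega_ju_j\|=\|aW\|\le Cj^{1/2}N,\qquad k\|HW\|\le\|AW\|+Cj^{3/2}N,
\end{equation}
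and the last three inner products in \eqref{eq:carleman} contribute at most
\[
 C\big(j^{3/2}ND+j^{1/2}N\|AW\|+j^2N^2\big).
\]

For the curvature term, use \eqref{eq:uj} and $v\cdot\partial_vu_{j-1}=(m-j)u_{j-1}$ to get
\[
 [X,H]W=\frac{\omega_j}{j}\,\mathsf Re\cdot\partial_eu_j+\Big((m-j)\vartheta(e)W+\omega_jR(e,v)e\cdot\partial_eu_{j-1}+(Xb)W\Big).
\]
The first summand has norm at most $CD$, and the second at most $Cj^{1/2}N$. Integrating by parts in $e$ and using \eqref{eq:gauss}, for large $j$,
\[
 -\Big\langle\frac{\omega_j}{j}\,\mathsf Re\cdot\partial_eu_j,\ \omega_ju_j\Big\rangle=\frac1{2j}\int\big(\tr\mathsf R-Q(\mathsf Re,e)\big)\omega_j^2u_j^2\ge\frac34D^2 .
\]
Therefore $-k\langle[X,H]W,EW\rangle\ge\frac j2D^2-Cj^{3/2}ND-Cj^2N^2$. Inserting this in \eqref{eq:carleman} and absorbing the cross terms gives
\[
 \|AW\|^2+jD^2\le Cj^2N^2 .
\]
Finally $\omega_jXu_j=-j(H-b)W$ has norm at most $Cj^{3/2}N$ by \eqref{eq:EWHW}. This proves \eqref{eq:induction}.

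It follows that $N_j\le C^{j}(j!)^{3/2}$. By polar coordinates, the coefficients of a homogeneous polynomial $P$ of degree $j$ are bounded by $C^j(j!)^{-1/2}\|P\|_Q$. So the $v$-derivatives of $u$ of order $j$ have $L^2$ norm at most $C^{j+1}j!$ on a fixed neighborhood of $(p,v_0)$. Sobolev embedding in $v$ and Taylor's formula finish the proof.
\end{proof}

\section{Continuation along planes: proof of Theorem \ref{thm:local}}\label{sec:continuation}

\subsection{Rescaling}

Choose coordinates $x=(t,y,z)\in\Rm\times\Rm\times\Rm^{n-2}$ centered at $p$, with $\Gamma(0)=0$, $v_0=\partial_t$ and $d\rho(0)=dy$. After multiplying $t$, $z$ and $v_0$ by positive constants, $u$ is supported near $p$ over
\[
 K=\{y\ge t^2-|z|^2\}.
\]
Pull everything back by $(t,y,z)\mapsto(\ell t,\ell^2y,\ell z)$, which preserves $K$, and keep the same notation. Since $\Gamma(0)=0$, the new Christoffel symbols are $O(\ell)$ on $|x|\le1$, together with each of their derivatives. By Proposition \ref{prop:analytic} and homogeneity, there is $r_1>0$, independent of $\ell$, such that $u$ extends holomorphically to the cone
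\begin{equation}\label{eq:cone}
 \{v\in\Cm^n:\ \ell|v^y|+|v^z|<r_1|v^t|\},
\end{equation}
with values in $L^2(|x|<1)$. The extension is homogeneous of degree $m-1$, is supported over $K$, and solves $Xu=f$ in distributions.

Put $\varphi_0=-y+\frac12(t^2+y^2)-2|z|^2$ and $r_0=10^{-4}$. On $|x|\le r_0$ we have $|\varphi_0|\le10^{-3}$. In this ball $\varphi_0<0$ on $K\setminus\{0\}$. Indeed, on $K$ we have $\varphi_0\le-y/4-|z|^2$ if $y\ge0$, and $\varphi_0\le-t^2-|z|^2/2$ if $y<0$. Choose $\eps>0$ with
\[
 \varphi_0\le-3\eps\quad\text{on }K\cap\{|x|=r_0\}.
\]

For $\sigma=(\sigma_1,\sigma_2)\in(\Rm^{n-2})^2$ put $e_1=(1,0,\sigma_1)$ and $e_2=(0,1,\sigma_2)$. Choose $\sigma_0\le\frac14$ so that, for small $\ell$, the vector $e_1+\lambda e_2$ lies in \eqref{eq:cone} whenever $|\sigma|\le2\sigma_0$ and $|\lambda|\le\coth(\eps/2)$. Write $w=(x,\sigma)$ and
\[
 \W=\{|x|<r_0,\ |\sigma|<\sigma_0\},\qquad\varphi=\varphi_0-3\eps|\sigma|^2/\sigma_0^2 .
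\]
We also write $K$ for $\{w\in\overline\W:x\in K\}$. Then
\begin{equation}\label{eq:phi}
 |\varphi|\le2\cdot10^{-3}\ \text{ on }\overline\W,\qquad\varphi\le0\ \text{ on }K,\qquad\varphi\le-3\eps\ \text{ on }K\cap\partial\W .
\end{equation}
The parameter $\ell$ is chosen last, small in terms of these data. If $n=2$, the variables $z$ and $\sigma$ are absent.

\subsection{The equations on the space of planes}

Define
\[
 v_\theta=\cos\theta\,e_1+\sin\theta\,e_2,\qquad U(w,\theta)=u(x,v_\theta).
\]
Since $|\tan\theta|\le\coth\Im\theta$, the function $U$ is defined and holomorphic for $\Im\theta>\eps/2$. It equals $\cos^{m-1}\theta$ times a bounded $L^2$-valued function, so
\begin{equation}\label{eq:series}
 U=\sum_{j\ge1-m}U_j(w)e^{ij\theta},
\end{equation}
and each $U_j$ is supported in $K$. Our aim is to show that $U_j=0$ near $w=0$ for $j\ge m$.

Decompose $\Gamma=\Gamma^te_1+\Gamma^ye_2+(0,0,G)$, where $G$ is a symmetric bilinear form with values in $\Rm^{n-2}$. Introduce the real vector fields
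\[
 X^0_i=e_i\cdot\partial_x-\sum_{l=1}^2G(e_i,e_l)\cdot\partial_{\sigma_l}\quad(i=1,2),\qquad X_1^\mu=\partial_{\sigma_2^\mu},\quad X_2^\mu=-\partial_{\sigma_1^\mu}\quad(1\le\mu\le n-2).
\]
The equation $Xu=f$, and the fact that $U$ depends on $\sigma$ only through $v_\theta$, become
\begin{equation}\label{eq:system}
 P^\mu U:=\big(\cos\theta\,X_1^\mu+\sin\theta\,X_2^\mu+a^\mu\partial_\theta+b^\mu\big)U=F^\mu,\qquad0\le\mu\le n-2 .
\end{equation}
Here $a^\mu=b^\mu=F^\mu=0$ for $\mu\ge1$, and $F^0=f(x,v_\theta)$. The remaining coefficients are given by
\[
 -\Gamma^t(v_\theta,v_\theta)e_1-\Gamma^y(v_\theta,v_\theta)e_2=a^0\,\partial_\theta v_\theta+b'v_\theta,\qquad b^0=(m-1)b' .
\]
Thus $a^0$ and $b^0$ are real trigonometric polynomials in $\theta$ of degree at most $3$, with smooth coefficients of size $O(\ell)$. In particular, \eqref{eq:system} is equivalent to a family of relations each involving finitely many $U_j$. Since $G$ is symmetric,
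\begin{equation}\label{eq:brackets}
 [X_1^0,X_2^0]=O(\ell)\cdot\partial_\sigma,\qquad[X_1^\mu,X_2^\mu]=0,\quad[X_1^\mu,X_2^0]\equiv\partial_{z^\mu}\bmod\partial_\sigma\quad(\mu\ge1).
\end{equation}

\begin{lemma}\label{lem:hypo}
On an open subset of $\{\Im\theta>0\}$, every $L^2_{\rm loc}$ solution of \eqref{eq:system} that is holomorphic in $\theta$ is smooth.
\end{lemma}

\begin{proof}
The real and imaginary parts $V_l$ of $\partial_{\bar\theta}$ and of the vector field parts of the $P^\mu$ span the distribution generated by the $X_i^\mu$, $\partial_{\Re\theta}$ and $\partial_{\Im\theta}$. By \eqref{eq:brackets}, for each of these complex fields the bracket of its real and imaginary parts lies in that distribution. Integration by parts therefore gives, for test functions $\phi$ supported in a fixed compact set,
\[
 \sum_l\|V_l\phi\|\le C\Big(\sum_\mu\|P^\mu\phi\|+\|\partial_{\bar\theta}\phi\|+\|\phi\|\Big).
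\]
By \eqref{eq:brackets} again, the $V_l$ and their brackets span the tangent space. H\"ormander's inequality \cite{Ho} then states that $\|\phi\|_{H^\delta}\le C(\sum\|V_l\phi\|+\|\phi\|)$ for some $\delta>0$. So the first-order system is subelliptic, and the usual bootstrap with Friedrichs mollifiers gives smoothness.
\end{proof}

In particular, $U$ is smooth near $\overline\W\times\{\Im\theta\ge\eps\}$, and
\begin{equation}\label{eq:apriori}
 \|U_j\|_{C^1(\overline\W)}\le Ce^{\eps j}.
\end{equation}

\subsection{A family of barriers}

Let $\psi>0$ be smooth on $\overline\W$, and restrict functions holomorphic in $\theta$ to the slice $\theta=\xi+i\psi(w)$, $\xi\in\Rm/2\pi\mathbb Z$. A field $Z$ on $\W$ acts on the restriction as $Z-i(Z\psi)\partial_\xi$. So $P^\mu$ acts as
\begin{equation}\label{eq:slice}
 P^\mu_\psi=\cosh\psi\,Y_1^\mu+i\sinh\psi\,Y_2^\mu+b^\mu,\qquad Y_i^\mu=Z_i^\mu+\alpha_i^\mu\partial_\xi,
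\end{equation}
where
\begin{align*}
 Z_1^\mu&=\cos\xi\,X_1^\mu+\sin\xi\,X_2^\mu,&\alpha_1^\mu&=\tanh\psi\,Z_2^\mu\psi+\frac{\Re a^\mu}{\cosh\psi},\\
 Z_2^\mu&=-\sin\xi\,X_1^\mu+\cos\xi\,X_2^\mu,&\alpha_2^\mu&=-\coth\psi\,Z_1^\mu\psi+\frac{\Im a^\mu}{\sinh\psi}.
\end{align*}
For each $\mu$, omitting the superscript,
\begin{equation}\label{eq:Ybracket}
 [Y_1,Y_2]=[X_1,X_2]-\alpha_1Y_1-\alpha_2Y_2+\big(Y_1\alpha_2-Y_2\alpha_1+\alpha_1^2+\alpha_2^2\big)\partial_\xi .
\end{equation}
By \eqref{eq:brackets}, this equals $\K^\mu\partial_\xi$ modulo the span of all the fields $Y_i^{\mu'}$, for a smooth real function $\K^\mu$.

For $|c|\le\eps$ and $0<s\le2\eps^2$, define $\psi=\psi_{c,s}>0$ and $B$ by
\[
 \psi-\frac s\psi=c-\varphi,\qquad B=\Big(\psi+\frac s\psi\Big)^{-1}.
\]
Then $B^{-2}=(c-\varphi)^2+4s$, so $\psi\le B^{-1}\le10^{-2}$. By \eqref{eq:phi},
\begin{equation}\label{eq:edges}
 \psi_{c,s}>2\eps\ \text{ on }K\cap\partial\W,\qquad\psi_{\eps,s}\ge\eps\ \text{ and }\ \psi_{-\eps,2\eps^2}\ge\eps\ \text{ on }K .
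\end{equation}

\begin{lemma}\label{lem:levi}
If $\ell$ is small, then on every slice $\psi=\psi_{c,s}$,
\[
 [Y_1^0,Y_2^0]=\K^0\partial_\xi+\sum_{\mu,i}O(B)\,Y_i^\mu,\qquad\K^0\ge B/5 .
\]
Moreover $\alpha_i^\mu=O(B)$ and $|d\psi|=O(\psi B)$. The constants do not depend on $c$ or $s$.
\end{lemma}

\begin{proof}
For any vector field $Z$ on $\overline\W$,
\[
 Z\psi=-\psi B\,Z\varphi,\qquad Z^2\psi=-\psi B\,Z^2\varphi+\frac{2\kappa}{\psi}(Z\psi)^2,\qquad\kappa=\frac s{\psi^2+s}\in(0,1).
\]
Since $a^0$ is real for real $\theta$, both $\Re a^0/\cosh\psi$ and $\Im a^0/\sinh\psi$ are smooth in $(w,\xi,\psi)$ up to $\psi=0$, and are $O(\ell)$ in $C^1$. Hence the $\alpha_i^\mu$ and their $\xi$-derivatives are $O(B)$. It follows that the terms involving $a^0$ or $[X_1^0,X_2^0]$ contribute $O(\ell B)$ to $\K^0$. Writing $Z_i=Z_i^0$, the rest of \eqref{eq:Ybracket} gives
\begin{align*}
 \K^0+O(\ell B)={}&-\coth\psi\,Z_1^2\psi-\tanh\psi\,Z_2^2\psi+\frac{2(Z_1\psi)^2}{\sinh^2\psi}-\frac{2(Z_2\psi)^2}{\cosh^2\psi}\\
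 ={}&\psi B\big(\coth\psi\,Z_1^2\varphi+\tanh\psi\,Z_2^2\varphi\big)\\
 &+2\Big(\frac1{\sinh^2\psi}-\frac{\kappa\coth\psi}\psi\Big)(Z_1\psi)^2-2\Big(\frac1{\cosh^2\psi}+\frac{\kappa\tanh\psi}\psi\Big)(Z_2\psi)^2 .
\end{align*}
When $\ell=0$, we have $Z_i^2\varphi\ge1-4|\sigma|^2\ge\frac34$ and $|Z_i\varphi|\le\frac32$. So for small $\ell$ we have $Z_i^2\varphi\ge\frac12$ and $|Z_i\varphi|\le2$. Since $\psi\coth\psi\ge1$, the coefficients of $(Z_1\psi)^2$ and $(Z_2\psi)^2$ in the last line are at least $-2$ and $-4$. As $\psi B\le1$, the right side is at least
\[
 \tfrac12B-24\psi^2B^2\ge\big(\tfrac12-24\psi\big)B\ge\tfrac14B .\qedhere
\]
\end{proof}

\subsection{Continuation across the barriers}

Call $\psi$ \emph{admissible} if $\limsup_{j\to\infty}\|e^{-j\psi}U_j\|_{L^2(\W)}^{1/j}\le1$. In that case \eqref{eq:series} converges in $L^2_{\rm loc}$ on $\{\Im\theta>\psi(w)\}$ and solves \eqref{eq:system} there. By Lemma \ref{lem:hypo} the sum is smooth.

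\begin{lemma}\label{lem:hartogs}
Every $\psi_{c,s}$ is admissible.
\end{lemma}

\begin{proof}
Fix $s$. The set of $c\in[-\eps,\eps]$ for which $\psi_{c,s}$ is admissible is closed. It contains $\eps$, by \eqref{eq:apriori} and \eqref{eq:edges}. It therefore suffices to show that if $\psi=\psi_{c,s}$ is admissible, then so is $\psi-\tau_1$ for some constant $\tau_1>0$. Constants in this proof may depend on $\psi$.

\smallskip
\emph{Step 1: localization.} By \eqref{eq:edges} there is $\chi\in C_c^\infty(\W)$ with $\psi>3\eps/2$ on $K\cap\supp(1-\chi)$. By \eqref{eq:apriori}, $(1-\chi)e^{-j\psi}U_j=O(e^{-\eps j/2})$. Put
\[
 V_j=\chi e^{-j\psi}U_j,\qquad E_j=\|V_j\|+j^{-1}\sum_{\mu,i}\|X_i^\mu V_j\|\quad(j\ge1).
\]
Since $U$ is smooth on the slice $\psi+\delta$, we have $E_j=O(e^{\delta j})$ for every $\delta>0$. For small real $\tau$, consider the formal series $V^\tau=\sum e^{\tau j}V_je^{ij\xi}$. The function $F^0$ has only finitely many Fourier modes, and $d\chi$ is supported in $\supp(1-\chi)$. Hence the $j$-th mode of $P^\mu_{\psi-\tau}V^\tau$ is $O(e^{\tau j-\eps j/2})$.

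\smallskip
\emph{Step 2: an estimate on frequency windows.} Choose $\tau_0>0$ so that $\psi-\tau>0$ and $\K^0>0$ on the slices $\psi-\tau$, $|\tau|\le\tau_0$. On such a slice, let $V\in C_c^\infty(\W\times\Rm/2\pi\mathbb Z)$ and $D_\xi=-i\partial_\xi$. Integration by parts in \eqref{eq:slice} gives
\[
 \|P^\mu_{\psi-\tau}V\|^2\ge c_1\sum_i\|Y_i^\mu V\|^2+\Re\langle\lambda^\mu D_\xi V,V\rangle-C\|V\|\Big(\|V\|+\sum_{\mu',i}\|Y_i^{\mu'}V\|\Big),
\]
where $c_1>0$ and $\lambda^\mu=\cosh(\psi-\tau)\sinh(\psi-\tau)\K^\mu$. Add these inequalities, giving those with $\mu\ge1$ a small fixed weight so that the positive function $\lambda^0$ dominates.

Let $A\ge1$ and $L=A\sqrt N$, and suppose that $V$ has modes only in $[N-L,N+L]$. Then $\|(D_\xi-N)V\|\le L\|V\|$. So for $N\ge N_0(A)$,
\begin{equation}\label{eq:window}
 N\|V\|^2+\sum_{\mu,i}\|Y_i^\mu V\|^2\le C\sum_\mu\|P^\mu_{\psi-\tau}V\|^2 .
\end{equation}
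Here and below, $C$ is independent of $A$, $N$ and $\tau$.

Apply \eqref{eq:window} to $V=\chi_1((D_\xi-N)/L)V^\tau$, where $\chi_1\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. The operator $P^\mu_{\psi-\tau}$ is a combination of $X_i^\mu$, $\partial_\xi$ and $1$ whose coefficients are trigonometric polynomials in $\xi$ of degree at most $3$. So its commutator with the cutoff, applied to $V^\tau$, has $j$-th mode bounded by $C(N/L)\sum_{|l-j|\le3}e^{\tau l}E_l$. Also $\|X_i^\mu V\|\le C\sum_{l}\|Y_{l}^\mu V\|+CN\|V\|$. Since $N/L^2=A^{-2}$, we obtain
\begin{equation}\label{eq:blocks}
 \sum_{|j-N|\le L/2}e^{2\tau j}E_j^2\le C\sum_{|j-N|\le2L}e^{2\tau j}\big(A^{-2}E_j^2+e^{-\eps j}\big).
\end{equation}

\emph{Step 3: summation.} Let $\tau_1=\min(\tau_0,A^{-2},\eps/4)$. For $J\ge1$ put
\[
 \Lambda_J(j)=\tau_1\int_0^j\frac{J-l}{J+l}\,dl,\qquad\beta_j=e^{\Lambda_J(j)}E_j .
\]
We have $|\Lambda_J'|\le\tau_1$ and $|\Lambda_J''(j)|\le\tau_1/(2j)$. So on $|j-N|\le2L$, the function $\Lambda_J$ differs from its tangent line at $N$ by at most $2$. Using \eqref{eq:blocks} with $\tau=\Lambda_J'(N)$ gives
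\[
 \sum_{|j-N|\le L/2}\beta_j^2\le C\sum_{|j-N|\le2L}\big(A^{-2}\beta_j^2+e^{-\eps j/2}\big).
\]
Divide by $L$ and sum over integers $N\ge N_0$. If $N_0$ is large, each $j\ge2N_0$ receives total weight at least $\frac12$ on the left, and each $j$ receives at most $10$ on the right. The sum $\sum\beta_j^2$ is finite, because $\Lambda_J'\to-\tau_1$ and $E_j$ grows subexponentially. For $A$ large we can therefore absorb, and we get a bound for $\sum\beta_j^2$ independent of $J$. Letting $J\to\infty$ yields $\sum e^{2\tau_1j}E_j^2<\infty$. Together with Step 1, this shows that $\psi-\tau_1$ is admissible.
\end{proof}

\subsection{Growth at real directions}

From now on $c=-\eps$, and we regard $s$ as the function
\[
 s(w,\theta)=\Im\theta\,\big(\Im\theta+\eps+\varphi(w)\big)\qquad\text{on }\{\Im\theta>0\}.
\]
Its positive level sets are the slices $\psi_{-\eps,s}$. By Lemma \ref{lem:hartogs}, $U$ is smooth on $\{s>0\}$.

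\begin{lemma}\label{lem:growth}
There are $C$ and $k$ such that $|U|\le Cs^{-k}$ for $0<s\le2\eps^2$.
\end{lemma}

\begin{proof}
Let $k\ge1$ and $0<s_1<2\eps^2$. Consider a positive maximum of $(s-s_1)^k|U|$ over $\{w\in\overline\W,\ s_1\le s\le2\eps^2\}$. We must bound it independently of $s_1$. If it is attained where $s=2\eps^2$ or $w\in\partial\W$, the bound follows from \eqref{eq:edges}. If $|U|\le1/s$ at the maximum point, the bound is clear. We show that for $k$ large, no other case occurs.

Suppose it does. Write $U=e^{g+ih}$ near the maximum point, with $g,h$ real. By the Cauchy--Riemann equations, at that point
\begin{equation}\label{eq:lower}
 \partial_\xi h=-\frac{\partial g}{\partial\Im\theta}=\frac{k\,(\psi+s/\psi)}{s-s_1}\ge\frac k\psi .
\end{equation}
On the slice through the point, \eqref{eq:slice} gives, with $R^\mu=F^\mu/U-b^\mu$,
\[
 Y_1^\mu h=-\tanh\psi\,Y_2^\mu g+\frac{\Im R^\mu}{\cosh\psi},\qquad Y_2^\mu h=\coth\psi\,Y_1^\mu g-\frac{\Re R^\mu}{\sinh\psi}.
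\]
The restriction of $g$ to the slice has a maximum at the point. So there $Y_i^\mu g=0$, $(Y_i^0)^2g\le0$ and $|Y_i^\mu h|\le C/\psi$. Since $1/|U|<s\le\psi$ and $\alpha_i^0=O(B)$, also $|Y_i^0R^0|\le CB$. Using $|d\psi|=O(\psi B)$, we find
\[
 [Y_1^0,Y_2^0]h=\coth\psi\,(Y_1^0)^2g+\tanh\psi\,(Y_2^0)^2g+O(B/\psi)\le CB/\psi .
\]
By Lemma \ref{lem:levi} and \eqref{eq:lower}, the left side is at least $(k/5-C)B/\psi$. The constants do not depend on $k$ or $s_1$, so this is impossible for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
On $\W'=\{w\in\W:\varphi>-\eps/2\}$, Lemma \ref{lem:growth} gives $|U|\le C(\Im\theta)^{-k}$ for small $\Im\theta$. Hence $|U_j|\le Cj^k$ for $j\geq1$, and
\[
 U^+=\sum_{j\ge1-m}U_je^{ij\xi}
\]
is a distribution on $\W'\times\Rm/2\pi\mathbb Z$, supported over $K$. It solves $P^0U^+=F^0$ with $\theta=\xi$ real. This equation has real coefficients and real right side. So $\Im U^+$ solves a homogeneous real transport equation, and its support is a union of trajectories.

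When $\ell=0$, the trajectory through $(0,\xi)$ projects to the line $x=\tau(\cos\xi,\sin\xi,0)$, $\sigma=0$. For a small fixed $\tau_2>0$, this line stays in $\W'$ for $|\tau|\le\tau_2$, and at least one of the two endpoints is outside $K$. By compactness in $\xi$, the same holds for small $\ell$ and for all trajectories starting near $w=0$. Therefore $U^+$ is real near $w=0$, and $U_j=\overline{U_{-j}}=0$ there for $j\ge m$.

Since also $U(w,\theta+\pi)=(-1)^{m-1}U(w,\theta)$, the function $U$ is a homogeneous polynomial of degree $m-1$ in $(\cos\theta,\sin\theta)$. The map $\lambda\mapsto u(x,e_1+\lambda e_2)$ is holomorphic on $|\lambda|<\coth(\eps/2)$. So, near $e_1$, the original function $u(x,\cdot)$ restricts to a polynomial of degree $m-1$ on the plane spanned by $e_1$ and $e_2$. Any real $v$ near $\partial_t$ and $e$ near $\partial_y$ span such a plane, so $(e\cdot\partial_v)^mu(x,v)=0$. This is a polynomial identity in $e$, and hence $\partial_v^mu=0$ near $(p,v_0)$. By homogeneity, $u$ is an $(m-1)$-tensor there.
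\end{proof}

\section{Proofs of the remaining results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:support}]
The set $\U_0$ of regular $\zeta$ is open and nonempty. It is locally invariant under the flow, because $f$ vanishes near the endpoints and the total integrals vanish. Suppose that $\U_0\ne\U$. Take a hypersurface transversal to $X$ at a boundary point of $\U_0$. In it, choose an open coordinate ball contained in $\U_0$ with a boundary point $\zeta_0\notin\U_0$. Let $\beta$ be a defining function of the ball, negative inside, and transport it by the flow along the orbit of $\zeta_0$.

Near $\Phi_{t_0}\zeta_0$, put $u=\int_{-t_0}^0f\circ\Phi_s\,ds$. This function is smooth, homogeneous of degree $m-1$, locally independent of $t_0$, and solves $Xu=f$. Regularity of $(\zeta_0,t_0)$ means that $\partial_v^mu=0$ near $\Phi_{t_0}\zeta_0$. We know that $\partial_v^mu=0$ where $\beta<0$.

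Call $t_0$ \emph{exceptional} if $\partial_v\beta=0$ at $\Phi_{t_0}\zeta_0$. This says that the nonzero covector $d\beta(\zeta_0)$ annihilates the Jacobi fields vanishing at $t_0$. For two distinct times, these $n$-dimensional spaces of Jacobi fields are complementary. So at most one time is exceptional.

Suppose that $t_0$ is not exceptional. In a suitable neighborhood of $\Phi_{t_0}\zeta_0$, the set $\{\beta<0\}$ has nonempty connected fibers. On it $u$ equals a smooth tensor $q$, so $f=\ds q$ near $\gamma_{\zeta_0}(t_0)$ and $X(u-q)=0$. For $t$ near $t_0$, the point $(\zeta_0,t)$ is regular exactly when $u-q=0$ near $\Phi_t\zeta_0$, and this does not depend on $t$. The times $0$ and $1$ are regular, since $u=0$ nearby. Thus all non-exceptional times are regular.

Let $t_0\in(0,1)$ be exceptional, and write $(p,v_0)=\Phi_{t_0}\zeta_0$. Add to $\beta$ a large multiple of the squared distance to $\zeta_0$ in the transversal. This shrinks $\{\beta<0\}$ and makes $\partial_v^2\beta$ positive definite near $(p,v_0)$. Let $v(x)$ be the minimum point of $\beta(x,\cdot)$ in a small ball about $v_0$, and put $\rho(x)=\beta(x,v(x))$. Then $\rho$ is smooth, $\rho(p)=0$ and $d\rho(p)=\partial_x\beta\ne0$. Differentiating $X\beta=0$ in $v$ shows that, at $\Phi_s(p,v_0)$,
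\[
 \beta=0,\qquad\partial_v\beta=-s\,d\rho(p)+O(s^2).
\]
So $\rho\le-cs^2$ along this geodesic for some $c>0$, and $\rho$ satisfies the conditions of Theorem \ref{thm:local}.

Define the smooth tensor $q(x,e)=(e\cdot\partial_v)^{m-1}u(x,v(x))/(m-1)!$, with $q=0$ if $m=0$. The fibers of $\{\beta<0\}$ are convex, so $u=q$ on this set. Hence $X(u-q)=f-\ds q$ vanishes over $\{\rho<0\}$. Fix a small $s_0>0$. Near $\Phi_{\pm s_0}(p,v_0)$ the function $u$ is a tensor, and every fiber meets $\{\beta<0\}$. So $u=q$ there.

Now take $(x,v)$ close to $(p,v_0)$ with $\rho(x)<0$. By concavity of $\rho$, its geodesic stays in $\{\rho<0\}$ on $[0,s_0]$ or on $[-s_0,0]$. Therefore $(u-q)(x,v)=0$. Theorem \ref{thm:local}, applied to $u-q$, shows that $(\zeta_0,t_0)$ is regular. So $\zeta_0\in\U_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AdSlocal}]
By \eqref{eq:proj}, $\hat f=\rho^{m-1}f\in\rho^\nu\Cev$ has vanishing $\widehat\nabla$-integrals on $\G_\delta(p,v_0)$, and it suffices to write $\hat f=\widehat X\hat q$ near $p$ with $\hat q\in\rho^{\nu+1}\Cev$. By Lemma \ref{lem:jets} we may assume that $\hat f$ extends smoothly by zero to $\rho<0$.

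Put $u=\int_{-s_0}^0\hat f\circ\widehat\Phi_s\,ds$ near $(p,v_0)$, with $s_0$ small. By \eqref{eq:convex}, each nearby geodesic on $[-s_0,s_0]$ has its ends in $\{\rho<0\}$, and meets $\{\rho>0\}$ in at most one arc, which belongs to $\G_\delta(p,v_0)$. So $u$ is homogeneous, $\widehat Xu=\hat f$, and $u=0$ where $\rho<0$. By Theorem \ref{thm:local}, $u$ is a smooth tensor $\hat q$. It vanishes for $\rho<0$, and hence to infinite order on $\partial M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AdSglobal}]
By Lemma \ref{lem:jets} we may assume that $\hat f$ extends smoothly by zero across $O$. Let $\U$ consist of the parameterized $\widehat\nabla$-segments without conjugate points that prolong a geodesic of $\G$ into $\{\rho<0\}$ at both ends. This set is open. It is connected, because $\G$ is connected and the prolongations can be shortened. By the previous proof, sufficiently short segments are regular. Apply Theorem \ref{thm:support}.
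\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vacuum}]
(a) Extend $Y$ and $\omega$ independently of $r$, and put $\widetilde Y=Y+\omega r\partial_r$. Then $f=\mathcal L_{\widetilde Y}g$ lies in $r^{-2}\Cev$, and
\[
 If(\gamma)=2\big[g(Y,\dot\gamma)+\omega\,\dot r/r\big]_{t=-\infty}^{t=\infty}.
\]
As $t\to\pm\infty$ we have $\dot r/r\to\mp1$. The restriction of $g(\dot\gamma,\cdot)$ to the level sets of $r$ equals $h_\rho(d\gamma/d\tau,\cdot)$, so it converges, locally uniformly in $y_\pm$. Apply the first variation formula to $\gamma\cap\{r\ge\eps\}$ and let $\eps\to0$. This gives $[g(Y,\dot\gamma)]_{-\infty}^\infty=(Y_{y_-}+Y_{y_+})L$.

Thus \eqref{eq:covariance} says that $If=0$. Theorem \ref{thm:AdSlocal}, with $m=2$ and $\nu=0$, gives $f=\ds q=\frac12\mathcal L_{q^\sharp}g$ with $q\in\Cev$. The dual field $q^\sharp$ vanishes on $\partial M$. So $\widetilde Y-\frac12q^\sharp$ is a Killing field with boundary value $Y$.

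(b) The given $L$ satisfies \eqref{eq:covariance} for the translations, rotations, dilation and special conformal fields of $\eta$. These span a space of dimension $n(n+1)/2$. By (a), $g$ has that many independent Killing fields on a connected one-sided neighborhood of $p$. So it has constant curvature there, and by \eqref{eq:metric} the constant is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:timelike}]
By \cite{BS} there is a smooth function $T:M\to\Rm$, increasing to the future, with timelike gradient and with every level set a Cauchy surface. Rescale it so that $|T|<1$ on $K$. Let $\U$ be the set of future timelike $\zeta$ with $T(\gamma_\zeta(0))<-1$ and $T(\gamma_\zeta(1))>1$. This set is open. It is connected, because it fibers over the future unit vectors at $\{T=0\}$ with connected fibers.

The set $(J^+(K)\cup J^-(K))\cap\{T=0\}$ is compact. A timelike geodesic through any other point of $\{T=0\}$ misses $K$. So Theorem \ref{thm:support} applies. For future timelike $(x,v)$, let $u(x,v)$ be the integral of $f$ over the past half of its geodesic. Then $\partial_v^mu=0$ everywhere. The future cones are connected, so $u$ is a smooth tensor $q$, and $f=\ds q$. Clearly $q=0$ outside $J^+(K)$. Since $If=0$, also $q=0$ outside $J^-(K)$.
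\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deformation}]
The sets $J^\pm(K)$ do not depend on $s$, because the metrics agree outside $K$. Let $\gamma_s$ be a family of geodesics as in the statement, with common initial velocity. Their endpoints are fixed. So are their energies, which can be computed at the initial point. The first variation of energy gives $I_{g_s}(\partial_sg_s)=0$.

By Theorem \ref{thm:timelike}, $\partial_sg_s=\frac12\mathcal L_{q_s^\sharp}g_s$ with $q_s$ supported in $J^+(K)\cap J^-(K)$. The integral formula for $q_s$ shows that it is smooth in $s$. The flow of $-\frac12q_s^\sharp$ pulls $g_s$ back to $g_0$, and $\Psi_s$ is its inverse.
\end{proof}

\end{document}
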